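\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Convex domains with corners]{Convex domains with generic corners and non-compact automorphism group}
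\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the bounded convex domains in $\Cb^d$ with piecewise $C^\infty$ boundary, generic corners and non-compact automorphism group. Every such domain fibers holomorphically over a complex face of its boundary, the fibers are polynomial ellipsoids, and there is an explicit global normal form. Nothing is assumed about the Levi form or the type of the faces, or about the way in which orbits approach the boundary.
\end{abstract}

\maketitle

\section{Introduction}

The biholomorphisms of a bounded domain $\Omega\subset\Cb^d$ form a Lie group $\Aut(\Omega)$. This group is non-compact exactly when the \emph{limit set} $\Lc(\Omega)\subset\partial\Omega$, the set of boundary accumulation points of its orbits, is non-empty. A basic problem is to list the domains with smooth or piecewise smooth boundary for which this happens~\cite{IK}. Among strongly pseudoconvex domains only the ball occurs~\cite{W,R}.

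Two longer lists are known. Fix weights $\mu_j=1/(2m_j)$ with $m_1,\dots,m_m$ positive integers. A real polynomial on $\Cb^m$ is \emph{balanced} if it has the form
\[
P(z)=\sum_{\mu\cdot\alpha=\mu\cdot\beta=1/2}a_{\alpha\beta}z^\alpha\bar z^\beta .
\]
When $P>0$ away from $0$, the domain $\{\abs w^2+P(z)<1\}$ is a \emph{polynomial ellipsoid}. It is biholomorphic to $\{\im w>P(z)\}$.

\begin{theorem}[Bedford--Pinchuk \cite{BP}]\label{thm:BP}
A smoothly bounded convex domain of finite type with non-compact automorphism group is biholomorphic to a polynomial ellipsoid.
\end{theorem}

\begin{theorem}[Kim \cite{K}, Zimmer \cite{Z1}]\label{thm:KZ}
A bounded generic analytic polyhedron with non-compact automorphism group splits off a polydisk factor.
\end{theorem}

Kim proved Theorem~\ref{thm:KZ} for convex polyhedra. Convexity was removed in $\Cb^2$ by Kim, Krantz and Spiro~\cite{KKS} and in all dimensions by Zimmer; see also~\cite{FW}. These theorems lie at opposite ends of the following class.

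\begin{definition}
A bounded domain $\Omega$ has \emph{generic corners} if there are a neighborhood $U$ of $\Ob$ and real functions $\rho_1,\dots,\rho_N\in C^\infty(U)$ with $\Omega=\{x\in U:\rho_j(x)<0\text{ for all }j\}$, such that for every $\xi\in\partial\Omega$ the forms $\partial\rho_j(\xi)$ with
\[
j\in I(\xi):=\{j:\rho_j(\xi)=0\}
\]
are $\Cb$-linearly independent. The \emph{faces} are the sets $S_j=\{\xi\in\partial\Omega: j\in I(\xi)\}$, and we put $S_j^\circ=\{\xi\in\partial\Omega:I(\xi)=\{j\}\}$.
\end{definition}

The results for this class that we know of either restrict the Levi form of the faces (see also~\cite{S}) or require a much larger group~\cite{P,PW}. Even for $N=1$, the convex case without finite type has been known only under further hypotheses, for instance that $\Lc(\Omega)$ meets two closed complex faces~\cite{Z2}. In this paper we treat all convex domains with generic corners.

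If $\Omega$ is convex and $\xi\in\partial\Omega$, let $V(\xi)$ be the complex subspace of vectors $X$ such that $\xi+\lambda X\in\Ob$ for all small $\lambda\in\Cb$. The \emph{complex face} $F(\xi)$ is the relative interior of $\Ob\cap(\xi+V(\xi))$.

\begin{definition}
Let $F$ be a point or a bounded convex domain with generic corners. A \emph{model over $F$} is a domain
\[
\Dc=\Big\{(w,z,v)\in\Cb\times\Cb^m\times F:\ \im w>P(z,v)+\re\sum_{\mu_j=1/2}\gamma_j(v)z_j+\psi(v)\Big\},
\]
where $m\ge0$, each $P(\cdot,v)$ with $v\in\overline F$ is balanced and positive away from $0$, and $\gamma_j$, $\psi$ and the coefficients of $P$ are smooth on $\overline F$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\Cb^d$ be a bounded convex domain with generic corners. Then $\Aut(\Omega)$ is non-compact if and only if $\Omega$ is biholomorphic to a model. In that case one can take the base to be a complex face $F\subset\Lc(\Omega)$ with $F\subset S_j^\circ$ and $\partial F\subset\bigcup_{i\ne j}S_i$ for some $j$, and one can take $P$ convex.
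\end{theorem}

In particular $\Omega$ admits a holomorphic submersion onto $F$ all of whose fibers are biholomorphic to polynomial ellipsoids. Every model is realized by a domain with corners, though not necessarily by a convex one.

\begin{proposition}\label{prop:converse}
Every model is biholomorphic to a bounded domain with generic corners.
\end{proposition}

\begin{remark}
The fibration is in general not a product. Let $\varrho(v)=2-\abs v^2$. The domains
\[
\{\abs{w-i\varrho(v)}<\varrho(v),\ \abs v<1\}\quad\text{and}\quad\{\abs w^2+\abs z^2/\varrho(v)<1,\ \abs v<1\}
\]
are convex with generic corners. They are biholomorphic to the models $\{\im w>1/(2\varrho)\}$ and $\{\im w>\abs z^2/\varrho\}$ over the disk. Both have strongly pseudoconvex boundary points, where the holomorphic sectional curvature of the Bergman metric tends to a negative constant~\cite{KY}. So neither is biholomorphic to a product.
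\end{remark}

\begin{corollary}\label{cor:main}
Let $\Omega$ be a bounded convex domain with generic corners and non-compact automorphism group.
\begin{enumerate}
\item At most one of the sets $S_j^\circ$ contains a strongly pseudoconvex point.
\item If all faces are Levi-flat, then $\Omega$ is biholomorphic to $\Delta\times F$.
\item If $\partial\Omega$ is smooth, then $\Omega$ has finite type and is biholomorphic to a polynomial ellipsoid.
\end{enumerate}
\end{corollary}

Part (2) recovers Kim's splitting. Part (3) removes the type hypothesis from Theorem~\ref{thm:BP}, and it contains the convex case of the Greene--Krantz conjecture~\cite{GK} that orbits accumulate only at points of finite type (see~\cite{KK,Z2} for partial results). We use convexity throughout, so our theorem does not contain the non-convex case of Theorem~\ref{thm:KZ}.

\subsection{Outline of the proof}
As in~\cite{F1,K,BP}, rescaling produces a vector field $Z$ whose flow exists for all times in the upper half-plane. Bedford and Pinchuk study the Taylor expansion of such a field at a boundary zero. They rely on finite type, both to extend $Z$ to the boundary and to assign weights. We have to do without it.

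In Section~\ref{sec:reg} we show that $Z$ is nevertheless smooth on $\Ob$, corners included. The normal component is handled by reflection with almost analytic extensions, in the style of~\cite{PK}. The other components are then controlled by a maximum principle with weight $e^{A\abs x^2}$, suggested by Kohn's weighted estimates~\cite{Ko}. In Section~\ref{sec:face} a second rescaling makes $Z$ complex tangent to all faces but one. In Section~\ref{sec:asym} we show that $Z$ vanishes to second order on a complex face $F$, and we read off the weights from the invariance of the Kobayashi metric. This gives finite type transverse to $F$. In Section~\ref{sec:proof} we compare the two ends of a boundary orbit, using the fact that its conormal extends holomorphically, as for Lempert's stationary disks~\cite{L}. This forces the model to be balanced.

\subsection{Basic notation}
\begin{itemize}
\item $\Delta$ is the unit disk and $\Hc$ is the upper half-plane.
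\item $k_D$ and $K_D$ are the Kobayashi metric and distance, with $k_\Hc(\tau;1)=1/(2\im\tau)$. We omit the subscript for $\Omega$.
\item Vector fields are identified with $\Cb^d$-valued maps, and $DZ$ is the complex derivative of $Z$. A field is \emph{complete} if its flow exists for all real times.
\item $\lambda^\mu z=(\lambda^{\mu_1}z_1,\dots,\lambda^{\mu_m}z_m)$. On $\overline\Hc$ we take arguments in $[0,\pi]$.
\item $\lesssim$ and $\asymp$ denote inequality and equality up to positive constants.
\end{itemize}

\section{The Kobayashi metric and rescaling}

In this section $D$ is a convex domain containing no complex line. Then $K_D$ is complete and $k_D(x;\cdot)$ is a norm. If $s$ is the largest number with $x+s\Delta X\subset D$, then $1/(2s)\le k_D(x;X)\le1/s$.

\begin{lemma}\label{lem:harnack}
Suppose $g>0$ is concave on $D$, or is the imaginary part of a holomorphic function. Then $g(y)\ge e^{-2K_D(x,y)}g(x)$. This applies to $g=1/k_D(\cdot\,;X)$ for each $X\neq0$.
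\end{lemma}

\begin{proof}
The second case is the Schwarz lemma. A positive concave function is an infimum of positive affine functions, which gives the first case. The function $1/k_D(\cdot\,;X)$ is concave because convex combinations of holomorphic disks in $D$ lie in $D$.
\end{proof}

\begin{lemma}\label{lem:shadow}
Let $Y$ generate a semigroup $\Psi_s$, $s\ge0$, of holomorphic self-maps of $D$. Let $y(s)$ be a $C^1$ curve in $D$ and put $E(s)=\int_0^sk_D(y;y'-Y(y))$. Then $K_D(\Psi_sy(0),y(s))\le E(s)$. If the $\Psi_s$ are automorphisms and $X'=DY(y)X$, then
\[
\abs{\log k_D(y(s);X(s))-\log k_D(y(0);X(0))}\le2E(s).
\]
\end{lemma}

\begin{proof}
Compare $(y,X)(s+h)$ with the image of $(y,X)(s)$ under $\Psi_h$. The base points differ by $h(y'-Y(y))+o(h)$ and the vectors differ by $o(h)$. Now use that $\Psi_h$ does not increase distances, and Lemma~\ref{lem:harnack}.
\end{proof}

\begin{lemma}\label{lem:liouville}
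Let $b$ be a holomorphic vector field on a bounded convex domain $D$. Suppose that for a set of $\lambda\in\Cb^*$ whose arguments are dense, there are holomorphic self-maps $\Psi_\sigma$ of $D$ with $\Psi_\sigma=\id+\sigma\lambda b+o(\sigma)$ locally uniformly as $\sigma\downarrow0$. Then $b=0$.
\end{lemma}

\begin{proof}
We have $K_D(v,\Psi_{s/n}^nv)\le nK_D(v,\Psi_{s/n}v)\to s\abs\lambda k_D(v;b(v))$. So these Euler polygons stay in a compact set and converge to the integral curve of $\lambda b$. Hence the holomorphic integral curve of $b$ through $v$ is, at time $t$, within distance $\abs tk_D(v;b(v))$ of $v$. It is therefore entire and bounded, so it is constant.
\end{proof}

\begin{theorem}[Frankel \cite{F1,F2}; see also \cite{KK}]\label{thm:frankel}
Let $\Omega$ be a bounded convex domain, $p\in\Omega$ and $\varphi_n\in\Aut(\Omega)$. After passing to a subsequence, there are affine automorphisms $A_n$ such that $A_n\Omega$ converges in the local Hausdorff topology to a convex domain $\Dc$ without complex lines, and $A_n\varphi_n(p)$ converges in $\Dc$. For any such $A_n$ the Kobayashi metrics converge locally uniformly, and a subsequence of $A_n\varphi_n$ converges to a biholomorphism $\Omega\to\Dc$.
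\end{theorem}

\section{The boundary near a corner}

From now on $\Omega$ is a bounded convex domain with generic corners, and $p\in\Omega$ is a base point. Put
\[
\delta=\min_j(-\rho_j),\qquad\theta_j=-2i\,\partial\rho_j,\qquad \ell_{j,\xi}(x)=\theta_j(\xi)(x-\xi)\quad(\xi\in S_j).
\]
Then $\delta$ is comparable to the distance to $\partial\Omega$, which is a concave function. Also $d\rho_j=-\im\theta_j$, and $\ell_{j,\xi}$ maps $\Omega$ into $\Hc$. Near each $\xi\in\partial\Omega$ we fix smooth vector fields $e_j$ with $\theta_i(e_j)=\delta_{ij}$ for $i,j\in I(\xi)$.

\begin{lemma}\label{lem:hopf}
$K(p,x)\le\frac12\log(1/\delta(x))+C$. Hence $\delta(x)\lesssim g(x)/g(p)\lesssim1/\delta(x)$, uniformly over all $g$ as in Lemma~\ref{lem:harnack}.
\end{lemma}

\begin{proof}
For $x$ near $\xi$ let $e=\sum_{j\in I(\xi)}e_j(x)$. Then $x+\tau e\in\Omega$ on the disk $\{\im\tau+\delta(x)>C\abs\tau^2\}$. The center of this disk is sent into a fixed compact set, and $0$ is at distance $\asymp\delta(x)$ from its boundary.
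\end{proof}

\begin{lemma}\label{lem:segment}
If $\eta\in S_i$, $\xi\in\Ob$ and $\im\ell_{i,\eta}(\xi)=0$, then $\xi\in S_i$ and $\theta_i(\xi)$ is a positive multiple of $\theta_i(\eta)$.
\end{lemma}

\begin{proof}
The form $n=d\rho_i(\eta)$ is an outer normal at every $x\in[\eta,\xi]$. So $n=\sum_{j\in I(x)}\lambda_j(x)d\rho_j(x)$ with unique coefficients $\lambda_j\ge0$. Extended by zero, these are continuous in $x$. At interior points of the segment the normal cone is contained in the normal cone at $\eta$, of which $n$ spans an extreme ray. So exactly one coefficient is non-zero at such points. By continuity it is $\lambda_i$ on the whole segment.
\end{proof}

\begin{lemma}\label{lem:faces}
Let $x_n\in\Omega$ converge to $\xi\in\partial\Omega$. If $X_n\to X$ and $k(x_n;X_n)$ is bounded, then $X\in V(\xi)$. If $y_n\to\eta$ and $K(x_n,y_n)$ is bounded, then $\eta\in F(\xi)$.
\end{lemma}

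\begin{proof}
In the first case $\Omega$ contains affine disks of a fixed radius about $x_n$ in the direction $X_n$. In the second, suppose $x_n+\lambda(y_n-x_n)\notin\Omega$. Some affine map $\Omega\to\Hc$ vanishes at this point, so $\abs{\log\abs{1-1/\lambda}}\le2K(x_n,y_n)$. Thus $\lambda$ avoids fixed neighborhoods of $0$ and $1$. Now let $n\to\infty$.
\end{proof}

Call a holomorphic vector field $Z$ on $\Omega$ a \emph{translation field} if some biholomorphism onto a convex domain $\Dc$ takes $Z$ to a constant vector $\hat e\ne0$ with $\Dc+\overline\Hc\hat e\subset\Dc$. The lines parallel to $\hat e$ meet $\Dc$ in half-planes. So the complex flow $\Phi_t(x)$ of $Z$ is defined for $\im t>-R(x)$, where
\[
R(x):=\frac1{2k(x;Z(x))},\qquad R(\Phi_tx)=R(x)+\im t .
\]
Lemma~\ref{lem:harnack} applied on $\Dc$, and Lemma~\ref{lem:hopf}, give
\begin{equation}\label{eq:R}
R(y)\ge e^{-2K(x,y)}R(x),\qquad\delta\lesssim R\lesssim1/\delta,\qquad\abs Z\lesssim1/\delta .
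\end{equation}

\begin{proposition}\label{prop:field}
Suppose $\varphi_n\in\Aut(\Omega)$ and $q_n=\varphi_n(p)\to\xi\in\partial\Omega$. Pass to a subsequence and relabel the faces so that $\epsilon_n:=\delta(q_n)=-\rho_1(q_n)$, and put $e=e_1(\xi)$. Then the fields $Z_n=\epsilon_n(D\varphi_n)^{-1}e$ satisfy $\abs{Z_n}\le C/\delta$, and a subsequence converges to a translation field.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:hopf}, $\abs{Z_n(x)}\lesssim\epsilon_nk(\varphi_nx;e)\lesssim\epsilon_n/\delta(\varphi_nx)\lesssim1/\delta(x)$.

Take $A_n$ and $\Dc$ from Theorem~\ref{thm:frankel}. Since $k(q_n;\epsilon_nX)\lesssim\abs X$, we may assume that the linear maps $\epsilon_nDA_n$ converge. Write $\hat X$ for the limit of $\epsilon_nDA_nX$. Flowing from $q_n$ along $-ie_1$ for time $\epsilon_n$ we reach a point $\xi_n\in S_1$. The function $\ell_{1,\xi_n}$ shows that $k(q_n;\epsilon_ne)\gtrsim1$, so $\hat e\ne0$.

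If $X$ is interior to the tangent cone of $\Omega$ at $\xi$, then for some $s>0$ and all large $n$ the segment $[q_n,q_n+sX]$ lies in $\Omega$. Hence $\hat X$ lies in the recession cone of $\Dc$. That cone is closed, and $\overline\Hc e$ lies in the closed tangent cone. So $\Dc+\overline\Hc\hat e\subset\Dc$. Finally $Z_n$ converges to the pull-back of $\hat e$ by $\lim A_n\varphi_n$.
\end{proof}

\section{Boundary regularity of vector fields}\label{sec:reg}

\begin{theorem}\label{thm:reg}
Let $Z$ be a complete holomorphic vector field on $\Omega$ with $\abs Z\lesssim1/\delta$. Then $Z\in C^\infty(\Ob)$, and $\theta_j(Z)$ is real on $S_j$ for every $j$.
\end{theorem}

In this section we assume $0\in\Omega$, so that $\delta(\lambda x)\gtrsim\delta(x)+1-\lambda$ for $0\le\lambda\le1$. We put $Z_\lambda(x)=Z(\lambda x)$.

\subsection{Weak tangency}
The first lemma is a form of Barrett's duality on domains with corners~\cite{B}.

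\begin{lemma}\label{lem:pair}
The pairing $\ip{g,\chi}=\int_\Omega g\chi$ extends from square integrable holomorphic $g$ to all holomorphic $g$ with $\abs g\le\delta^{-d-2}$, for $\chi\in C^\infty(\Ob)$. It satisfies $\abs{\ip{g,\chi}}\le C\|\chi\|_{C^{d+3}}$ and is continuous under pointwise convergence of $g$ subject to this bound.
\end{lemma}

\begin{proof}
By genericity and a partition of unity, there is a smooth field $\overline Y$ of type $(0,1)$ such that $\mathcal T=\sum x_i\partial_{x_i}+\overline Y$ satisfies $\mathcal T\rho_j=0$ on $S_j$ for all $j$. On holomorphic functions, $1+\mathcal T$ is inverted by $Jg(x)=\int_0^1g(sx)\,ds$, and $J^{d+3}g$ is uniformly bounded. Define $\ip{g,\chi}=\int_\Omega J^{d+3}g\cdot(1+\mathcal T^{\mathrm t})^{d+3}\chi$, where $\mathcal T^{\mathrm t}$ is the formal transpose. Integration by parts produces no boundary terms. So this equals $\int g\chi$ when $g$ is holomorphic near $\Ob$, and by dilation when $g\in L^2$.
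\end{proof}

Let $d\sigma_j$ be surface measure on $S_j$ divided by $\abs{d\rho_j}$. For a holomorphic field $Y\in C^\infty(\Ob)$, the divergence theorem gives
\begin{equation}\label{eq:flux}
\sum_j\int_{S_j}\chi\,\theta_j(Y)\,d\sigma_j=-2i\int_\Omega(\chi\dv Y+Y\chi).
\end{equation}
By Lemma~\ref{lem:pair}, for fields with $\abs Y\le C/\delta$ these distributions are uniformly bounded and depend continuously on $Y$.

\begin{lemma}\label{lem:weak}
As $\lambda\uparrow1$, $\im\theta_j(Z_\lambda)\to0$ in the sense of distributions on $S_j^\circ$.
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the real flow of $Z$. The operators $U_sf=(f\circ\Phi_s)\det D\Phi_s$ are unitary on the Bergman space, and $\frac d{ds}U_sf=\dv(Z\,U_sf)$. Let $f,g$ be holomorphic polynomials. Then $\abs{U_sf}\lesssim\delta^{-d}$, so $(U_sf-f)/s$ is $O(\delta^{-d-2})$ and converges pointwise to $\dv(fZ)$. Differentiating $\int U_sf\,\bar g=\int f\,\overline{U_{-s}g}$ with Lemma~\ref{lem:pair} gives
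\[
\ip{\dv(fZ),\bar g}+\overline{\ip{\dv(gZ),\bar f}}=0 .
\]
By \eqref{eq:flux} this says that $\sum_j\int\chi\im\theta_j(Z_\lambda)\,d\sigma_j\to0$ for $\chi=f\bar g$. Such functions span a dense subspace of $C^{d+4}(\Ob)$, and the functionals are uniformly bounded on that space.
\end{proof}

\subsection{The normal component}
Fix an integer $q\ge1$. Let $\nabla^lZ$ be the collection of complex derivatives of order $l$. Let $B(y)$ be the ball about $y$ of radius $\frac12\operatorname{dist}(y,\partial\Omega)$.

\begin{lemma}\label{lem:reflect}
If $\delta(y)=-\rho_j(y)$ is small and $\abs\alpha=q$, then
\[
\abs{\theta_j(y)(\partial^\alpha Z(y))}\lesssim1+\max_{B(y)}\Big(\delta(y)\abs{\nabla^qZ}+\sum_{l<q}\abs{\nabla^lZ}\Big).
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta(y)$. We may assume $y$ is near a point $\xi$ with $j\in I(\xi)$. Complete the $e_i$ to a frame by smooth fields $L_a$ annihilated by all $\theta_i$, $i\in I(\xi)$. Consider
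\[
T=e_j+\sum_{i\ne j}s_ie_i+\sum_au_aL_a,\qquad\tfrac14\le s_i\le\tfrac12,\quad\abs u\le1 .
\]
The flow of $T$ preserves every $\rho_i$, $i\in I(\xi)$, while $d\rho_i(iT)=-s_i$, where $s_j=1$. Flowing from $y$ along $-iT$ for time $\delta$ we reach a point $\zeta\in S_j^\circ$. Let $\gamma$ be the integral curve of $T$ through $\zeta$. Let $\Gamma(\tau)$ and $a(\tau)$ be almost analytic extensions of $\gamma$ and $\theta_j\circ\gamma$, depending smoothly on $\zeta$ and $T$. On an upper half-disk of fixed size we have $\delta(\Gamma(\tau))\gtrsim\im\tau$. Moreover
\begin{equation}\label{eq:Gamma}
\Gamma(i\delta)=y+O(\delta^2),\qquad\partial_\tau\Gamma(i\delta)=T(y)+O(\delta),\qquad a(i\delta)=\theta_j(y)+O(\delta).
\end{equation}

Put $G_\lambda=a(Z_\lambda\circ\Gamma)$ and $G=a(Z\circ\Gamma)$. These are $O(1/\im\tau)$, and $\bar\partial G_\lambda$ vanishes to infinite order on $\Rb$, uniformly in $\lambda$, $\zeta$ and $T$. For a test function $\phi$ on $\Rb$, Stokes' theorem applied to an almost analytic extension of $\phi$ shows that $\int\phi\,G_\lambda\,dt$ converges as $\lambda\uparrow1$, locally uniformly in $\zeta\in S_j^\circ$. Integrating against test functions in $\zeta$ and using Lemma~\ref{lem:weak}, we see that $\int\phi\im G_\lambda\,dt\to0$ for each $\zeta$ and each $\phi$.

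Let $\chi$ be a cutoff which equals $1$ near $0$, is real on $\Rb$, and has $\bar\partial\chi$ flat along $\Rb$. Apply the Cauchy--Pompeiu formula to $\chi G_\lambda$ at $\tau\in\Hc$ and at $\bar\tau$, and add the first identity to the conjugate of the second. For $\tau$ near $0$ we get
\[
G_\lambda(\tau)=\frac1\pi\int_\Rb\frac{\chi\im G_\lambda}{t-\tau}\,dt+C_\lambda(\tau)+\overline{C_\lambda(\bar\tau)},
\]
where $C_\lambda$ is the Cauchy transform of $\bar\partial(\chi G_\lambda)$, extended by zero to the lower half-plane. The integral tends to $0$, and $C_\lambda$ is bounded in every $C^l$. Hence $\abs{\partial_\tau^qG(i\delta)}\le C$.

Expand this derivative and use \eqref{eq:Gamma} together with the Cauchy estimate $\delta\abs{\nabla^{q+1}Z}\lesssim\max_{B(y)}\abs{\nabla^qZ}$ near $y$. We obtain the stated bound for
\[
\theta_j(y)\big(\nabla^qZ(y)[T(y),\dots,T(y)]\big).
\]
A homogeneous holomorphic polynomial of degree $q$ has coefficients bounded by its values on these vectors $T(y)$, so the lemma follows.
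\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}
For $A\ge1$ and $0<\eta<1$ put
\[
\omega=\delta^2\Big(\frac\delta{\delta+\eta}\Big)^q,\qquad Q=\max_{\abs\alpha=q,\ x\in\Omega}\abs{\partial^\alpha Z(x)}\,\omega(x)e^{A\abs x^2},\qquad m(y)=\frac{Qe^{-A\abs y^2}}{\omega(y)} .
\]
The maximum is attained because $\abs{\nabla^qZ}\lesssim\delta^{-q-1}$. We show that for a suitable $A$ the number $Q$ is bounded independently of $\eta$. Assume $Q\ge1$. Below, $C$ and the implied constants depend on neither $A$ nor $\eta$.

We have $m((1-s)y)\lesssim m(y)(1+s/\delta(y))^{-2}e^{CAs}$. Integrate in $s\in[0,1]$, splitting at $s=1/A$. This shows that there is $\delta_A>0$, independent of $\eta$, such that for $\delta(y)\le\delta_A$,
\[
1+\sum_{l<q}\abs{\nabla^lZ(y)}\lesssim1+\int_0^1m((1-s)y)\,ds\lesssim\delta(y)m(y).
\]
Shrinking $\delta_A$, we may assume $m\asymp m(y)$ on $B(y)$. So Lemma~\ref{lem:reflect} gives
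\begin{equation}\label{eq:normal}
\abs{\theta_j(y)(\partial^\alpha Z(y))}\lesssim\delta(y)m(y)\qquad\text{if }-\rho_j(y)=\delta(y)\le\delta_A .
\end{equation}

Let the maximum $Q$ be attained at $(\alpha,x)$, and suppose that $\delta(x)\le\delta_A/2$. Using the Hermitian product, define the holomorphic vector field
\[
Y(y)=m(x)^{-1}e^{2A\ip{y-x,x}}\partial^\alpha Z(y).
\]
Then $\abs{Y(x)}=1$. On the set $\{\delta(x)/2<\delta<2\delta(x)\}$ we have $\abs{Y(y)}\le Ce^{-A\abs{y-x}^2}$. By \eqref{eq:normal}, on this set also $\abs{\theta_j(Y)}\le C\delta$ whenever $-\rho_j=\delta$. Hence $\log\delta$ is $C$-Lipschitz along the complex flow of $Y$. So the holomorphic integral curve $y(\sigma)$ with $y(0)=x$ exists, and stays in this set, on a disk whose radius does not depend on $A$.

On that disk $\abs{y'}\le C$ and $\abs{y'(0)}=1$. So there is $\sigma_1>0$, independent of $A$, with $\abs{y(\sigma)-x}\ge\sigma_1/2$ for $\abs\sigma=\sigma_1$. The maximum principle gives $1=\abs{y'(0)}\le Ce^{-A\sigma_1^2/4}$, which is false for large $A$.

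For such an $A$ we therefore have $\delta(x)>\delta_A/2$, and $Q$ is bounded independently of $\eta$. Letting $\eta\to0$ gives $\abs{\nabla^qZ}\lesssim\delta^{-2}$. Since $q$ is arbitrary, radial integration shows that $Z\in C^\infty(\Ob)$. The last assertion now follows from Lemma~\ref{lem:weak}. \qed

\medskip
In particular every translation field $Z$ is smooth on $\Ob$. Its flow $\Phi_t$, $t\in\overline\Hc$, acts smoothly on $\Ob$ and is holomorphic in $t\in\Hc$. Thus $\theta_j(Z)\ge0$ on $S_j$. For real $t$, the map $\Phi_t$ is a diffeomorphism of $\Ob$ which preserves each face, since $\abs{d\rho_j(Z)}\lesssim\abs{\rho_j}$ on $\Ob$.

\section{Reduction to one face}\label{sec:face}

From now on $\Aut(\Omega)$ is non-compact.

\begin{proposition}\label{prop:oneface}
After relabeling the faces, there is a translation field $Z$ with $\theta_i(Z)=0$ on $S_i$ for all $i\ne1$.
\end{proposition}

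\begin{proof}
Proposition~\ref{prop:field} gives a first translation field. Choose real times $t_n\to\infty$ such that the time-$t_n$ maps $\varphi_n$ of its flow satisfy $q_n=\varphi_n(p)\to\xi\in\partial\Omega$. Apply Proposition~\ref{prop:field} to this sequence, and let $Z=\lim Z_n$. The $Z_n$ and $Z$ are smooth on $\Ob$.

Let $i\ne1$, $\zeta\in S_i^\circ$ and $\eta=\varphi_n(\zeta)\in S_i$. Then $\theta_i(\eta)\circ D\varphi_n(\zeta)=u\,\theta_i(\zeta)$ with $u>0$. Lemma~\ref{lem:hopf}, applied to $\im\ell_{i,\eta}\circ\varphi_n$ near $\zeta$, gives $u\gtrsim\im\ell_{i,\eta}(q_n)$. Hence
\[
\abs{\theta_i(Z_n)(\zeta)}=\frac{\epsilon_n\abs{\theta_i(\eta)(e)}}u\lesssim\sup_{\eta\in S_i}\frac{\epsilon_n\abs{\theta_i(\eta)(e)}}{\im\ell_{i,\eta}(q_n)} .
\]
The right side tends to $0$. To see this, let $\eta_n\to\eta$ in $S_i$. If $\im\ell_{i,\eta}(\xi)>0$, the quotient tends to $0$ because $\epsilon_n$ does. Otherwise Lemma~\ref{lem:segment} shows that $i\in I(\xi)$ and that $\theta_i(\eta)$ is proportional to $\theta_i(\xi)$. Then $\theta_i(\eta_n)(e)\to0$, while $\im\ell_{i,\eta_n}(q_n)\gtrsim\epsilon_n$.

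So $\theta_i(Z_n)\to0$ uniformly on $S_i^\circ$. By \eqref{eq:flux} and Lemma~\ref{lem:pair}, $\theta_i(Z)=0$ on $S_i$.
\end{proof}

Fix this field $Z$, with flow $\Phi_t$ and function $R$. Put $x_T=\Phi_{iT}(p)$. Since $R(x_T)\to\infty$, there are $T_n\to\infty$ with $x_{T_n}\to\xi\in\partial\Omega$.

\begin{lemma}\label{lem:open}
$\xi\in S_1^\circ$.
\end{lemma}

\begin{proof}
Suppose $\xi\in S_i$ with $i\ne1$. We may assume that $\Phi_{iT_n}$ converges to a map $\Pi:\Omega\to\Ob$. Then $\ell_{i,\xi}\circ\Pi\equiv0$ by the open mapping theorem. Choose $\zeta\in S_i^\circ$ with $\ell_{i,\xi}(\zeta)\ne0$, and put $h_t=\ell_{i,\zeta}\circ\Phi_t$.

Both $Z$ and $iZ$ are tangent to $S_i^\circ$. So $t\mapsto\Phi_t(\zeta)\in\Ob$ extends holomorphically to a full neighborhood of $t=0$, and the open mapping theorem gives $h_t(\zeta)\equiv0$. As $\im h_t\ge0$ on $\Ob$, it follows that $dh_t(\zeta)=u_t\theta_i(\zeta)$ with $u_t\ge0$. Since $u_t$ is holomorphic in $t$, we get $u_t\equiv1$.

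Now apply Julia's lemma to $\tau\mapsto h_t(\zeta+\tau e_i(\zeta))$ on a small disk tangent to $\Rb$ at $0$. It gives $\abs{h_t(\zeta+ise_i(\zeta))}\le2s$ for small $s>0$, uniformly in $t\in\overline\Hc$. Let $\eta$ be a limit point of $\Pi(\zeta+ise_i(\zeta))$ as $s\to0$. Then $\ell_{i,\zeta}(\eta)=\ell_{i,\xi}(\eta)=0$. By Lemma~\ref{lem:segment} these two affine functions are proportional. So $\ell_{i,\xi}(\zeta)=0$, a contradiction.
\end{proof}

\section{The asymptotic geometry along the limit face}\label{sec:asym}

Let $F=F(\xi)$ and $V=V(\xi)$. Then $V(\eta)=V$ for $\eta\in F$, and $\ell_{1,\xi}$ vanishes on $F$. By Lemma~\ref{lem:segment}, $F\subset S_1^\circ$, $\overline F\subset S_1$, and $\theta_1$ is a positive multiple of $\theta_1(\xi)$ along $\overline F$.

Choose affine coordinates $(w,z,v)\in\Cb\times\Cb^m\times V$ with $\xi=0$ and $w=\ell_{1,\xi}$. Write $v$ for $(0,0,v)$, and let $\nu=\partial_w$. Near $\overline F$ the hypersurface $\{\rho_1=0\}$ is a smooth graph $\im w=f(\re w,z,v)$. Near $F$ the function $f$ is convex and non-negative, $f(0,0,v)=0$, and $\Omega=\{\im w>f\}$. All estimates below are locally uniform in $v\in F$.

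For $\eta\in\overline F\cap S_1^\circ$ and small $\tau$ with $\abs\tau\asymp\im\tau=r$, we have
\begin{equation}\label{eq:kest}
\frac{\abs{X_w}}r+\abs X\lesssim k(\eta+\tau\nu;X)\lesssim\frac{\abs{X_w}}r+\frac{\abs X}{\sqrt r}.
\end{equation}
If $\eta\in F$, then $K(\eta+\tau\nu,ir\nu)$ is bounded, and $k(\eta+\tau\nu;X)\lesssim\abs X$ for $X\in V$.

\subsection{The two-jet of $Z$}

\begin{lemma}\label{lem:jet}
On $F$ we have $Z=0$ and $DZ=0$, and $R(v+ir\nu)\asymp1/r$. After multiplying $Z$ by a positive constant, $\partial_w^2Z_w=2$ and $\partial_w\partial_XZ_w=0$ on $F$ for all $X\in\ker dw$.
\end{lemma}

\begin{proof}
Since $\abs{Z(x_T)}\lesssim1/T$, we have $Z(0)=0$. By \eqref{eq:R} and Lemma~\ref{lem:harnack}, $k(x_T;Z(x_T+\tau\nu))\lesssim1/T$ for $\abs\tau\le c\,\delta(x_T)$. Also $K(p,x_T)\le\frac12\log T+C$, so $\delta(x_T)\gtrsim1/T$. The Cauchy estimate for the norm $k(x_T;\cdot)$ now shows that $k(x_T;\partial_wZ(x_T))$ is bounded. By Lemma~\ref{lem:faces}, $\partial_wZ(0)\in V$.

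Therefore $k(ir\nu;Z(ir\nu))\lesssim r$. With \eqref{eq:R} this gives $R(v+ir\nu)\asymp1/r$ for all $v\in F$. Consequently $Z=0$ on $F$, and $b:=\partial_wZ|_F$ takes values in $V$, again by Lemma~\ref{lem:faces}.

Fix $\tau\in\Hc$ and consider the maps $(\sigma,v)\mapsto\Phi_{\sigma/r}(v+r\tau\nu)$. They are bounded and holomorphic near $\Rb\times F$, and for real $\sigma$ they move $v+r\tau\nu$ a bounded Kobayashi distance. By Lemma~\ref{lem:faces}, a subsequential limit as $r\to0$ is a family of self-maps of $F$ of the form $\id+\sigma\tau b+O(\sigma^2)$. Since $\sigma$ can have either sign, Lemma~\ref{lem:liouville} gives $b=0$.

At the points $v+ir\nu+X$ with $X\in\ker dw$ and $\abs X\le c\sqrt r$ we have $R\asymp1/r$. So $\abs Z\lesssim r$ and $\abs{Z_w}\lesssim r^2$ there. By the Cauchy estimates, $\partial_XZ=O(r^{1/2})$ and $\partial_XZ_w=O(r^{3/2})$ at $v+ir\nu$. Hence $DZ=0$ and $\partial_w\partial_XZ_w=0$ on $F$.

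Put $c(v)=\frac12\partial_w^2Z_w(v)$. If $c(v)=0$, then \eqref{eq:kest} gives $R(v+ir\nu)\gtrsim r^{-3/2}$, which is false. Along the boundary curve $z=0$, $\re w=u$ over $v$, the non-negative function $\theta_1(Z)$ is a positive multiple of $c(v)u^2+O(u^3)$. So $c(v)>0$. Being holomorphic, $c$ is constant.
\end{proof}

\begin{lemma}\label{lem:cap}
$\partial F\subset\bigcup_{i\ne1}S_i$.
\end{lemma}

\begin{proof}
Suppose $\eta\in\partial F\cap S_1^\circ$. By continuity, $Z(\eta+\tau\nu)=\tau^2(\nu+X)+O(\tau^3)$ for some $X\in\ker dw$. For the curve $y(T)=\eta+(i/T)\nu$, \eqref{eq:kest} gives $k(y;y'-iZ(y))\lesssim T^{-3/2}$. This is integrable, so $K(x_T,y(T))$ is bounded by Lemma~\ref{lem:shadow}. Then Lemma~\ref{lem:faces} gives $\eta\in F$, a contradiction.
\end{proof}

\subsection{The weights}
Let $L(v)=\partial_wDZ(v)$ and $L=L(0)$. By Lemma~\ref{lem:jet}, $DZ(\tau\nu)=\tau L+O(\tau^2)$, and $L$ preserves $\ker dw$. Let $M$ be the restriction of $L$ to $\ker dw$.

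\begin{proposition}\label{prop:weights}
$M$ is diagonalizable with eigenvalues in $[0,1]$, and $\ker M=V$. For $X\in\ker dw$ and $\lambda\in\Cb$,
\[
k(ir\nu;X+\lambda\nu)\asymp\abs{r^{-M/2}X}+\abs\lambda/r .
\]
\end{proposition}

\begin{proof}
Define a norm on $\ker dw$ by $N_r(X)=\min_\lambda k(ir\nu;X+\lambda\nu)$. By \eqref{eq:kest}, $k(ir\nu;X+\lambda\nu)\asymp N_r(X)+\abs\lambda/r$ and $\abs X\lesssim N_r(X)\lesssim\abs X/\sqrt r$. We claim that
\begin{equation}\label{eq:step}
N_{r/2}\Big(\big(\tfrac{1\pm i}2\big)^MX\Big)=(1+O(\sqrt r))\,N_r(X).
\end{equation}

Let $\tau(s)=-1/(s+i/r)$, where $s$ runs from $0$ to $\pm1/r$. The endpoint is $\tau_\pm=ir(1\pm i)/2$. For $y=\tau\nu$ we have $k(y;y'-Z(y))\lesssim r^{3/2}$. Let $U$ be the propagator of $X'=DZ(y)X$. By Lemma~\ref{lem:shadow}, $U$ takes $k(ir\nu;\cdot)$ to $k(\tau_\pm\nu;\cdot)$ up to a factor $1+O(\sqrt r)$.

The function $\tau\mapsto1/k(\tau\nu;X)$ is positive and concave on the segment $\im\tau=r/2$, $\abs{\re\tau}\le c\sqrt r$. So $k(\tau_\pm\nu;\cdot)=(1+O(\sqrt r))k(\frac{ir}2\nu;\cdot)$.

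Since $\tau'=\tau^2$, we have $U=(\frac{1\pm i}2)^L+O(r)$. Modulo $\nu$, therefore,
\[
U(X+\lambda\nu)=\big(\tfrac{1\pm i}2\big)^MX+O(r\abs X+\abs\lambda).
\]
The error has $N_{r/2}$-norm $\lesssim\sqrt r\,k(ir\nu;X+\lambda\nu)$. Minimizing over $\lambda$ gives one inequality in \eqref{eq:step}, and the same argument for $U^{-1}$ gives the other.

Put $n_j(X)=N_{2^{-j}}(2^{-jM/2}X)$. By \eqref{eq:step},
\[
n_{j+1}(e^{\pm i\pi M/4}X)=(1+O(2^{-j/2}))\,n_j(X).
\]
Iterate from a fixed large $j_0$, with arbitrary signs. We get $n_j(e^{i\pi lM/4}X)\asymp\abs X$ uniformly for $\abs l\le j-j_0$ and $l\equiv j-j_0\pmod 2$. Taking $l\in\{0,1\}$ shows that $n_j(X)\asymp\abs X$, and so $N_r(X)\asymp\abs{r^{-M/2}X}$. It then follows that $e^{i\pi lM/4}$ is bounded over $l\in\mathbb Z$. So $M$ is diagonalizable with real eigenvalues, and these lie in $[0,1]$ by the bounds on $N_r$. Finally, by Lemma~\ref{lem:faces}, $N_r(X)$ stays bounded exactly when $X\in V$.
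\end{proof}

Choose the coordinates $z_j$ along eigenvectors of $M$, with eigenvalues $2\mu_j\in(0,1]$. Give $w$, $z_j$, $v$ the \emph{weights} $1$, $\mu_j$, $0$, and let $\Lambda_r(w,z,v)=(rw,r^\mu z,v)$. Then
\begin{equation}\label{eq:box}
k(v+ir\nu;\Lambda_rX)\asymp\abs X .
\end{equation}

\subsection{The tangent model}
By \eqref{eq:box}, $f(0,r^\mu z,v)\le r$ for $\abs z\le c$. So the Taylor series of $f(0,\cdot,v)$ has no terms of weight less than $1$. Since $f\ge0$, we have $\abs{df}\lesssim\sqrt f$. So the series of $\partial_uf(0,\cdot,v)$ has no terms of weight less than $1/2$. By Taylor's theorem there is $\epsilon>0$ such that, as $s\downarrow0$,
\begin{equation}\label{eq:f}
s^{-2}f(su,s^{2\mu}z,v)=f_0(z,v)+uf_1(z,v)+u^2f_2(v)+O(s^\epsilon)
\end{equation}
in $C^1$, for $u$ bounded and $\abs z\lesssim(\log s)^2$. Here $f_0$ and $f_1$ are polynomials in $z,\bar z$ of weights $1$ and $1/2$. Their coefficients, and $f_2$, are smooth on $\overline F$. The limit in \eqref{eq:f} is convex in $z$ for every real $u$. Hence $f_1$ is real linear in $z$, and it involves only the $z_j$ with $\mu_j=1/2$.

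The domains $\Lambda_r^{-1}\Omega$ converge to the convex domain
\[
\Omega_\infty=\{\im w>f_0(z,v),\ v\in F\}.
\]
By \eqref{eq:box} it contains no complex line. Since $R(\Lambda_rx)\asymp1/r$ on compact subsets of $\Omega_\infty$, the complete fields $r^{-1}\Lambda_r^*Z$ are locally bounded. Expand $Z$ along $F$ as a Taylor series in $(w,z)$, with coefficients holomorphic in $v$, and give $\partial_w$, $\partial_{z_j}$, $\partial_v$ the weights $-1$, $-\mu_j$, $0$. Then every term has weight at least $1$, and the part $Z_\infty$ of weight $1$ is a complete field on $\Omega_\infty$.

\begin{lemma}\label{lem:Zinf}
Let $E=\sum\mu_jz_j\partial_{z_j}$. Then $Z_\infty=w^2\partial_w+2wE+Y$, where the coefficients of $Y$ do not depend on $w$.
\end{lemma}

\begin{proof}
The complete holomorphic fields on $\Omega_\infty$ form a real Lie algebra, which contains $\partial_w$, $w\partial_w+E$ and $Z_\infty$. So $X=\partial_wZ_\infty-2(w\partial_w+E)$ is complete. It has weight $0$. By Lemma~\ref{lem:jet} and the choice of coordinates, $X$ vanishes to second order at $(i,0,0)\in\Omega_\infty$. Cartan's uniqueness theorem gives $X=0$.
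\end{proof}

\begin{lemma}\label{lem:base}
$F$ is a point or has generic corners.
\end{lemma}

\begin{proof}
For $v\in F$ we have $L(v)V=0$. By Lemma~\ref{lem:Zinf}, the map induced by $L(v)$ on $\Cb^d/V$ is triangular with respect to the weights, with diagonal entries $2$ and $2\mu_j$. By continuity the same holds at every $\eta\in\partial F$. So $L(\eta)\Cb^d+V=\Cb^d$.

Let $i\in I(\eta)\setminus\{1\}$. The field $Z$ vanishes to second order at $\eta$, and $\theta_i(Z)=0$ on $S_i$. So the holomorphic quadratic form $\theta_i(\eta)\circ D^2Z(\eta)$ vanishes on an open subset of a real hyperplane, and hence identically. In particular $\theta_i(\eta)\circ L(\eta)=0$. It follows that the forms $\theta_i(\eta)$, $i\in I(\eta)\setminus\{1\}$, remain independent on $V$. By Lemma~\ref{lem:cap}, near $\eta$ the set $F$ is open and closed in the locally connected wedge $\{v\in V:\rho_i(v)<0\text{ for }i\ne1\}$. So the two sets coincide near $\eta$.
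\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A model is invariant under $w\mapsto w+t$ for $t\in\Rb$, so its automorphism group is non-compact. We prove the converse, keeping the notation of Section~\ref{sec:asym}.

\subsection{Boundary orbits}
Give $w$ \emph{degree} $1$ and $z_j$ degree $2\mu_j$. Every term of $Z$ has weight at least $1$. Checking monomials against Lemmas~\ref{lem:jet} and~\ref{lem:Zinf}, we find
\begin{align*}
Z_w&=w^2+(\text{degree}>2),\\
Z_{z_j}&=2\mu_jwz_j+\beta_j(v)w^2+(\text{degree}>1+2\mu_j),\\
Z_v&=(\text{degree}>1),
\end{align*}
where we take $\beta_j=0$ unless $\mu_j=1/2$. Put $\tau=-1/w\in\overline\Hc$ and $y=\tau^{2\mu}z$. As long as $\abs\tau$ is large, $\abs y\le(\log\abs\tau)^2$ and $v$ stays in a compact subset of $F$, the flow in $\Ob$ satisfies
\[
\frac{d\tau}{dt}=1+O(\abs\tau^{-\epsilon}),\qquad\frac{dy}{dt}=\frac{\beta(v)}\tau+O(\abs\tau^{-1-\epsilon}),\qquad\frac{dv}{dt}=O(\abs\tau^{-1-\epsilon}).
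\]
Here and below $\epsilon>0$ may be decreased finitely many times.

Fix $y_0\in\Cb^m$ and $v_0\in F$. For large $t_0>0$ let $\zeta\in S_1^\circ$ be the point with $\re w=-1/t_0$, $z=t_0^{-2\mu}y_0$ and $v=v_0$. By \eqref{eq:f}, $\tau(\zeta)=t_0+O(1)$. Put $\zeta_t=\Phi_{t-t_0}(\zeta)$ for $t\in\overline\Hc$, and $\lambda=\log(t/t_0)$. Integrate the equations along $[t_0,\abs t]$ and then along a circular arc. The resulting estimates keep the orbit in the region where the equations hold. So for all $t\in\overline\Hc$ with $\abs t\ge t_0$,
\begin{equation}\label{eq:orbit}
\tau=t\,(1+O(\abs t^{-\epsilon})),\qquad y=y_\infty+\beta(v_\infty)\lambda+O(\abs t^{-\epsilon}),\qquad v=v_\infty+O(\abs t^{-\epsilon}),
\end{equation}
where $(y_\infty,v_\infty)\to(y_0,v_0)$ as $t_0\to\infty$.

For real $t$ the point $\zeta_t$ lies in $S_1^\circ$. Let $\theta=-2i\partial(f-\im w)$. Using $\abs{df}\lesssim\sqrt f$ and \eqref{eq:f}, we get
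\begin{equation}\label{eq:ham}
\theta(Z)(\zeta_t)=t^{-2}(1+O(\abs t^{-\epsilon}))\qquad(t\in\Rb,\ \abs t\ge t_0).
\end{equation}

\subsection{Comparing the two ends of an orbit}

\begin{lemma}\label{lem:monodromy}
$f_0(e^{-2\pi i\mu}z,v)=f_0(z,v)$ and $\beta=0$.
\end{lemma}

\begin{proof}
Define a covector
\[
c(t)=\frac{\theta(\zeta)}{\theta(Z)(\zeta)}\circ\big(D\Phi_{t-t_0}(\zeta)\big)^{-1}.
\]
It is holomorphic on $\Hc$ and continuous on $\overline\Hc$. It satisfies $c'=-c\circ DZ(\zeta_t)$, and $DZ(\zeta_t)\to0$ as $\abs t\to\infty$. So $\abs{c(t)}\le e^{o(\abs t)}$. For real $t$ with $\abs t\ge t_0$, the covector $c(t)$ annihilates the complex tangent space of $S_1$ and takes the value $1$ on $Z$. Thus $c(t)=\theta(\zeta_t)/\theta(Z)(\zeta_t)$.

Let $c_j$ be the $dz_j$-component of $c$, and put $g_j(t)=\frac i2t^{-2\mu_j}c_j(t)$. Suppressing $v=v_\infty$, define
\[
Q_+(y)=f_0(y)-f_1(y)+f_2,\qquad Q_-(y)=f_0(e^{-2\pi i\mu}y)-f_1(y)+f_2 .
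\]
For $t>0$ we have $\re w\sim-1/\abs t$ and $\abs t^{2\mu}z\sim y$. For $t<0$ we have $\re w\sim1/\abs t$ and $\abs t^{2\mu}z\sim e^{-2\pi i\mu}y$, up to the errors in \eqref{eq:orbit}. Also $f_1(e^{-2\pi i\mu}y)=-f_1(y)$. So \eqref{eq:f}, \eqref{eq:orbit} and \eqref{eq:ham} give
\[
g_j(t)=(\partial_jQ_\pm)(y_\infty+\beta\lambda)+o(1)\qquad(t\to\pm\infty),
\]
where $\partial_j=\partial/\partial y_j$. Now $\bar\lambda=\lambda$ for $t>0$, and $\bar\lambda=\lambda-2\pi i$ for $t<0$. Regard $Q_\pm$ as polynomials in $(y,\bar y)$. Then $g_j=p_\pm(\lambda)+o(1)$ as $t\to\pm\infty$, where
\begin{align*}
p_+(\lambda)&=\partial_jQ_+(y_\infty+\beta\lambda,\ \bar y_\infty+\bar\beta\lambda),\\
p_-(\lambda)&=\partial_jQ_-(y_\infty+\beta\lambda,\ \bar y_\infty+\bar\beta(\lambda-2\pi i)).
\end{align*}

Suppose $p_--p_+$ is a non-zero polynomial of degree $n$. The function $(g_j-p_+(\lambda))/\lambda^n$ is bounded on the boundary of $\{t\in\Hc:\abs t>2t_0\}$ and has exponential type zero. By the Phragm\'en--Lindel\"of principle it is bounded. But it has different limits at $+\infty$ and $-\infty$, which contradicts Lindel\"of's theorem. So $p_+=p_-$. Put $\lambda=0$ and let $t_0\to\infty$. For every $y$, every $j$ and every $v\in F$ we obtain
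\[
\partial_jQ_+(y,\bar y)=\partial_jQ_-(y,\bar y-2\pi i\bar\beta).
\]

The terms of weight $1-\mu_j$ show that the real polynomials $f_0(y)$ and $f_0(e^{-2\pi i\mu}y)$ have the same derivatives. So they are equal, and $Q_+=Q_-$. The terms of weight $\frac12-\mu_j$ then give $\sum_l\bar\beta_l\partial_j\bar\partial_lf_0=0$. Hence $f_0$ is harmonic on $\Cb\beta$. It is non-negative and vanishes at $0$, so it vanishes on $\Cb\beta$. Since $\Omega_\infty$ contains no complex line, $\beta=0$.
\end{proof}

A monomial $z^\alpha\bar z^{\alpha'}$ of weight $1$ is invariant under $e^{-2\pi i\mu}$ only if $\mu\cdot\alpha\in\{0,\frac12,1\}$. Therefore
\[
f_0=P+\re h,
\]
where $P$ contains only monomials with $\mu\cdot\alpha=\mu\cdot\alpha'=1/2$, and $h$ is a holomorphic polynomial of weight $1$ in $z$. The polynomial $P$ is the average of $f_0(e^{is\mu}z,v)$ over $s\in[0,2\pi]$. So it is convex and non-negative on $\Cb^m\times\overline F$.

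Suppose $P(z,v)=0$ with $z\ne0$ and $v\in\overline F$. By convexity $P(z/2,v/2)=0$, and $v/2\in F$. Then $f_0(\cdot,v/2)$ vanishes on the entire curve $s\mapsto e^{s\mu}z/2$. This gives a non-constant entire curve in $\Omega_\infty$, which is impossible. So $P>0$ for $z\ne0$. Restricting $P$ to the coordinate axes shows that $1/(2\mu_j)$ is an integer, so $P$ is balanced.

\begin{lemma}\label{lem:h}
$h$ is holomorphic in $v$.
\end{lemma}

\begin{proof}
Write the field of Lemma~\ref{lem:Zinf} as $Y=g\partial_w+Y'+Y''$, where $Y'$ and $Y''$ point in the $z$ and $v$ directions. Fix $z$, and take $A>\sup_Ff_0(z,\cdot)$. The $v$-component of the time-$\sigma$ flow of $Z_\infty$ at $(iA,z,v)$ is a self-map of $F$ of the form $\id+\sigma Y''(z,\cdot)+o(\sigma)$. Replacing $z$ by $\lambda^\mu z$ multiplies $Y''$ by $\lambda$. So Lemma~\ref{lem:liouville} gives $Y''=0$.

Since $Z_\infty$ is complete, $(dw-2i\partial f_0)(Z_\infty)$ is real on the hypersurface $\{\im w=f_0\}$. Evaluating at $w=if_0$ and using $2Ef_0=P+h$, we get
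\[
\im g+2f_0\im h-2\re(Y'f_0)=0 .
\]
The terms of weight $3/2$ in $z$ and $1/2$ in $\bar z$ give $Y'P=-ihP$. That is, $(Y'+2ihE)P=0$. For fixed $v$, the complex orbits of the holomorphic field $Y'+2ihE$ therefore lie in the compact level sets of $P$. So they are entire and constant, and $Y'=-2ihE$. Finally, $Y'$ is holomorphic in $v$.
\end{proof}

\subsection{The final rescaling}
Fix one of the orbits $\zeta_t$. Since $\theta(Z)(\zeta)>0$, the points $\zeta_{t+i}=\Phi_{t-t_0}(\zeta_{t_0+i})$, $t\in\Rb$, lie in $\Omega$ and form an orbit of $\Aut(\Omega)$. For large $t>0$ define
\[
A_t(w,z,v)=\big(t^2(w-\re w(\zeta_t)),\ t^{2\mu}z,\ v\big).
\]
By \eqref{eq:f} and \eqref{eq:orbit}, $A_t\Omega$ converges as $t\to\infty$ to
\[
\Dc'=\{\im w>f_0(z,v)-f_1(z,v)+f_2(v),\ v\in F\}.
\]
By Lemmas~\ref{lem:base} and~\ref{lem:h}, the map $w\mapsto w-ih(z,v)$ takes $\Dc'$ biholomorphically onto the model $\{\im w>P-f_1+f_2\}$. In particular $\Dc'$ contains no complex line, by Proposition~\ref{prop:converse}, which is proved independently below.

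The points $A_t\zeta_{t+i}$ are bounded. Indeed $\beta=0$ in \eqref{eq:orbit}, $\im w(\zeta_t)=O(t^{-2})$ by \eqref{eq:f}, and $Z_w=O(t^{-2})$ between $\zeta_t$ and $\zeta_{t+i}$. Their $v$-coordinates converge in $F$. The orbit map $\Hc\to\Omega$ gives $K(\zeta_{t_0+i},\zeta_{t+i})\le\log t+C$, so $\delta(\zeta_{t+i})\gtrsim t^{-2}$ by Lemma~\ref{lem:harnack}. Hence the points $A_t\zeta_{t+i}$ stay in a compact subset of $\Dc'$.

By Theorem~\ref{thm:frankel}, a subsequence of $A_t\Phi_{t-t_0}$ converges to a biholomorphism $\Omega\to\Dc'$. Along this subsequence $\Phi_{t-t_0}$ converges to the $v$-component of that biholomorphism, which maps $\Omega$ onto $F$. So $F\subset\Lc(\Omega)$. Together with Lemma~\ref{lem:cap}, this proves the theorem. \qed

\section{Proofs of Proposition~\ref{prop:converse} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
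Write $\gamma z=\sum\gamma_j(v)z_j$. By translating $w$ we may add a large constant to $\psi$. Then $\im w>0$ on $\Dc$, and
\[
H(w,z,v):=P(z,v)-\re(\bar w\,\gamma z)+\psi(v)\abs w^2\gtrsim P(z,v)+\abs w^2
\]
for $v\in\overline F$. The map $(w,z,v)\mapsto(-1/w,w^{-2\mu}z,v)$ takes $\Dc$ biholomorphically onto the bounded domain $\{\im w>H,\ v\in F\}$. Under $(w,z)\mapsto(sw,s^{2\mu}z)$, the functions $H$ and $\im w$ are homogeneous of degrees $2$ and $1$. So the differential of $H-\im w$ in $(w,z)$ is non-zero on its zero set, including at $(w,z)=0$. The remaining defining functions depend only on $v$, so the corners are generic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Let $i\ne1$. By boundary uniqueness, $Z\ne0$ on a dense subset of $S_i^\circ$. By Proposition~\ref{prop:oneface}, the complex orbit of each such point contains an analytic disk in $S_i^\circ$. So $S_i^\circ$ has no strongly pseudoconvex point.

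(2) The Levi leaf through $\xi$ lies in $F$, so $m=0$. Then $f$ is $(\re w)^2$ times a smooth function, and the boundaries of $A_t\Omega$ converge smoothly to $\{\im w=f_2(v)\}$ over $F$. So this hypersurface is Levi-flat, and $f_2$ is pluriharmonic. Since $F$ is convex, $f_2$ is the imaginary part of a holomorphic function. Hence $\Dc'$ is biholomorphic to $\Hc\times F$.

(3) Here we may take $N=1$. Lemma~\ref{lem:cap} gives $\partial F=\emptyset$, so the bounded set $F$ is a point. Thus $\Omega$ is biholomorphic to $\{\im w>P(z)\}$, and so to the ellipsoid $\{\abs w^2+P(z)<1\}$. The ellipsoid is convex with real analytic boundary, so it has finite type~\cite{DF}. Smoothly bounded convex domains satisfy Condition~R~\cite{BS}. So the biholomorphism extends to a diffeomorphism of the closures~\cite{BL}, and $\Omega$ has finite type.
\end{proof}

\begin{thebibliography}{KKS}

\bibitem[B]{B} D.~Barrett, \emph{Duality between $A^\infty$ and $A^{-\infty}$ on domains with nondegenerate corners}, Contemp. Math. 185 (1995), 77--87.

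\bibitem[BP]{BP} E.~Bedford and S.~Pinchuk, \emph{Convex domains with noncompact groups of automorphisms}, Mat. Sb. 185 (1994), no.~5, 3--26.

\bibitem[BL]{BL} S.~Bell and E.~Ligocka, \emph{A simplification and extension of Fefferman's theorem on biholomorphic mappings}, Invent. Math. 57 (1980), 283--289.

\bibitem[BS]{BS} H.~Boas and E.~Straube, \emph{Sobolev estimates for the $\bar\partial$-Neumann operator on domains in $\Cb^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. 206 (1991), 81--88.

\bibitem[DF]{DF} K.~Diederich and J.~E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978), 371--384.

\bibitem[F1]{F1} S.~Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. 163 (1989), 109--149.

\bibitem[F2]{F2} S.~Frankel, \emph{Applications of affine geometry to geometric function theory in several complex variables I}, Proc. Sympos. Pure Math. 52, Part~2 (1991), 183--208.

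\bibitem[FW]{FW} S.~Fu and B.~Wong, \emph{On a domain in $\Cb^2$ with generic piecewise smooth Levi-flat boundary and non-compact automorphism group}, arXiv:math/9709201.

\bibitem[GK]{GK} R.~Greene and S.~Krantz, \emph{Techniques for studying automorphisms of weakly pseudoconvex domains}, in Several complex variables (Stockholm, 1987/1988), Princeton Univ. Press, 1993.

\bibitem[IK]{IK} A.~Isaev and S.~Krantz, \emph{Domains with non-compact automorphism group: a survey}, Adv. Math. 146 (1999), 1--38.

\bibitem[K]{K} K.-T. Kim, \emph{Domains in $\Cb^n$ with a piecewise Levi flat boundary which possess a noncompact automorphism group}, Math. Ann. 292 (1992), 575--586.

\bibitem[KK]{KK} K.-T. Kim and S.~Krantz, \emph{Complex scaling and domains with non-compact automorphism group}, Illinois J. Math. 45 (2001), 1273--1299.

\bibitem[KKS]{KKS} K.-T. Kim, S.~Krantz and A.~Spiro, \emph{Analytic polyhedra in $\Cb^2$ with a non-compact automorphism group}, J. Reine Angew. Math. 579 (2005), 1--12.

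\bibitem[KY]{KY} K.-T. Kim and J.~Yu, \emph{Boundary behavior of the Bergman curvature in strictly pseudoconvex polyhedral domains}, Pacific J. Math. 176 (1996), 141--163.

\bibitem[Ko]{Ko} J.~J. Kohn, \emph{Global regularity for $\bar\partial$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. 181 (1973), 273--292.

\bibitem[L]{L} L.~Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109 (1981), 427--474.

\bibitem[P]{P} S.~Pinchuk, \emph{Homogeneous domains with piecewise smooth boundaries}, Math. Notes 32 (1982), 849--852.

\bibitem[PK]{PK} S.~Pinchuk and S.~Khasanov, \emph{Asymptotically holomorphic functions and their applications}, Mat. Sb. 134 (1987), 546--555.

\bibitem[PW]{PW} X.~Pu and L.~Wang, \emph{Finite volume quotients of bounded domains with piecewise smooth boundary}, arXiv:2610.19807.

\bibitem[R]{R} J.-P. Rosay, \emph{Sur une caract\'erisation de la boule parmi les domaines de $\Cb^n$ par son groupe d'automorphismes}, Ann. Inst. Fourier 29 (1979), 91--97.

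\bibitem[S]{S} A.~Sukhov, \emph{On the Wong--Rosay theorem}, arXiv:1904.12287.

\bibitem[W]{W} B.~Wong, \emph{Characterization of the unit ball in $\Cb^n$ by its automorphism group}, Invent. Math. 41 (1977), 253--257.

\bibitem[Z1]{Z1} A.~Zimmer, \emph{Generic analytic polyhedron with non-compact automorphism group}, arXiv:1603.09238.

\bibitem[Z2]{Z2} A.~Zimmer, \emph{Characterizing domains by the limit set of their automorphism group}, Adv. Math. 308 (2017), 438--482.

\end{thebibliography}

\end{document}
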